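\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\aL}{\mathfrak{a}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\lL}{\mathfrak{l}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
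\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{req}{Remark}

\title{\textbf{A Paley-Wiener-Schwartz theorem with division and the solvability of invariant systems on $G/K$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D$ be an invariant differential operator between homogeneous vector bundles on a symmetric space $G/K$ of non-compact type. We determine the Fourier image of the range of $D$ on compactly supported distributional sections. It is described by a growth condition and by formal divisibility by the Fourier transform of $D$. The case $D=\mathrm{Id}$ is the Paley-Wiener-Schwartz theorem of Olbrich and Palmirotta. As a consequence, we prove their solvability conjecture, the analogue of the Ehrenpreis-Malgrange theorem for systems, for all $G$ and all $D$.
\end{abstract}
\tableofcontents

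\section{Introduction}

The Paley-Wiener-Schwartz theorem identifies the compactly supported distributions on $\R^n$ with a space of entire functions of exponential type. The theory of systems of differential equations rests on a stronger statement, the division theorem of Ehrenpreis, Malgrange and Palamodov (\cite{Hor}, Sect.~7.6). For a matrix $D$ of operators with constant coefficients, it says that a compactly supported $f$ is of the form $Dv$, with $v$ compactly supported, as soon as the Fourier transform of $f$ is divisible by that of $D$ in formal power series at every point. By duality, a system $Du=g$ is solvable in $C^\infty(\R^n)$ whenever $g$ satisfies the integrability conditions.

On a symmetric space $X=G/K$ of non-compact type, the first theorem is well understood. The scalar case is due to Helgason \cite{Hel1}, and Paley-Wiener theorems on $G$ were proved by Arthur \cite{Art} and Delorme \cite{Del}. Van den Ban and Schlichtkrull \cite{BS} treated $K$-finite distributions. Olbrich and Palmirotta \cite{OP1} obtained a topological Paley-Wiener-Schwartz theorem for all distributional sections of homogeneous vector bundles.

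Much less is known about division. In (\cite{OP2}, Conj.~1), Olbrich and Palmirotta conjectured that the solvability theorem holds for every invariant system on $X$. They proved this for the hyperbolic plane, obtained partial results for its powers and for hyperbolic $3$-space, and reported that their method extends to all real hyperbolic spaces. The other cases known to us are those listed in \cite{OP2}. They are the de Rham complex, a single scalar operator \cite{Hel1}, elliptic operators \cite{Mal}, and operators occurring in resolutions of Harish-Chandra modules, by the theory of Kashiwara and Schmid \cite{KS,Kas}. The case of trivial bundles was announced in \cite{OSW}.

In this paper we prove the division theorem (Thm.~\ref{thm:main}) and the conjecture (Thm.~\ref{thm:solv}) without any restriction on the rank, the bundles or the operator. The group need not be linear. The difficulty is to obtain estimates that are uniform in the left $K$-type, and we get them by induction on the rank.

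Section~\ref{sect:FT} recalls the theorem of \cite{OP1} and defines the Paley-Wiener-Schwartz space of an operator. In Section~\ref{sect:Levi}, we restrict Fourier transforms to Levi subgroups. We show that one can return to $G$ after multiplying by a polynomial whose degree is linear in the $K$-type (Lem.~\ref{lem:b} \& Lem.~\ref{lem:transfer}). Section~\ref{sect:mult} constructs partitions of unity whose terms are divisible by these polynomials. In Section~\ref{sect:main}, this gives division up to an ideal of finite codimension in the center of the enveloping algebra (Prop.~\ref{prop:key}), and a homological argument removes the ideal. The applications are in Section~\ref{sect:solv}.

Several ideas are borrowed. The description of intertwining conditions by jets of differential operators is that of van den Ban and Souaifi \cite{BSo}, and the multipliers are those of Arthur \cite{Art}. Lem.~\ref{lem:b} follows Bernstein's use of $b$-functions \cite{Ber} and is related to the functional equation of Vogan and Wallach \cite{VW}. Our cut-off functions are of Ehrenpreis' type. Lem.~\ref{lem:HC} is a case of the Kashiwara-Schmid theorem, which we prove in order to cover non-linear groups. Its proof is close to the proof of Helgason's conjecture by Gimperlein, Kr\"otz, Kuit and Schlichtkrull \cite{GKKS}, who also construct Paley-Wiener functions by averaging over the Weyl group.

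\section{Fourier transforms and formal divisibility}\label{sect:FT}

Let $G=G_1\times\R^\ell$, where $G_1$ is a connected semi-simple Lie group with finite center and no compact factors, possibly trivial. The case of interest is $\ell=0$, but the induction needs the Euclidean factor. By the \emph{rank} of $G$ we mean the real rank of $G_1$.

Fix a maximal compact subgroup $K$, the Cartan decomposition $\g=\mathfrak k\oplus\pp$, and a minimal parabolic subgroup $P=MAN$ with Weyl group $W$. Put $X=G/K$ and $o=eK$. We write $\aL=\aL_1\oplus\R^\ell$ and, accordingly, $\lambda=(\lambda',\lambda'')\in\aL^*_\C$. For $\mu\in\widehat K$, let $|\mu|$ be the length of the highest weight. Isotypic components of spaces and vectors are denoted by $\NN[\mu]$ and $\psi_\mu$.

The constants $C,c>0$ never depend on $\mu$, on the integer $n$ used below, or on the spectral variables. We write $x\preceq y$ for $x\le C(1+|\mu|)^Cy$. An ideal is \emph{cofinite} if it has finite codimension.

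\subsubsection*{Fourier transform and multipliers}

Let $(\tau,E_\tau)$ be a finite-dimensional unitary representation of $K$, with associated bundle $\E_\tau$ and dual $\tilde\tau$. With the Iwasawa decomposition $g\in\mathbf k(g)\mathbf a(g)N$, the Fourier transform of $f\in C_c^{-\infty}(X,\E_\tau)$ is
\[
\F f(\lambda,k)=\langle f,e^\tau_{\lambda,k}\rangle,\qquad
e^\tau_{\lambda,k}(g)=\mathbf a(g^{-1}k)^{-\lambda-\rho}\,\tau(\mathbf k(g^{-1}k))^{-1}.
\]
We recall some facts from (\cite{OP1}, Prop.~6 \& Sect.~7). The map $f\mapsto\F f(\lambda,\cdot)$ is a $G$-map into the principal series induced from $\tau|_M$ and $\lambda$. For $\sigma\in\widehat M$, its $\sigma$-isotypic part is the operator $\pi_{\sigma,\lambda}(f)$, rewritten by Frobenius reciprocity.

Let $H^\tau$ be the space of $K$-finite $\varphi:K\to E_\tau$ with $\varphi(km)=\tau(m)^{-1}\varphi(k)$. The principal series actions make
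\[
\V_\tau:=\Pol(\aL^*_\C)\otimes H^\tau
\]
a $(\g,K)$-module. The distributional sections supported at $o$ form the projective $(\g,K)$-module $U(\g)\otimes_{U(\mathfrak k)}E_\tau$. We identify it with its Fourier image $\U_\tau\subset\V_\tau$, which is generated by the functions $k\mapsto\tau(k)^{-1}v$, $v\in E_\tau$. Invariant differential operators $D$ from $\E_\gamma$ to $\E_\tau$ are the same as $(\g,K)$-maps $\U_\gamma\to\U_\tau$. They act on Fourier transforms by multiplication by a polynomial $\hat D:\aL^*_\C\to\Hom_M(E_\gamma,E_\tau)$.

Let $\hh=\mathfrak t\oplus\aL_1$ be a Cartan subalgebra of $\g_1$ with $\mathfrak t\subset\mm$. Put $V=\hh^*_\C$ and $q=\dim V$, and let $V_\R$ be the real span of the roots. The Weyl groups of $\g_{1,\C}$ and $\mm_\C$ are $W_\g$ and $W_\mm$. Let $\Lambda_\sigma\in V_\R$ be the infinitesimal character of $\sigma$.

A $W_\mm$-invariant function $a$ on $V$ acts on $E_\tau$-valued functions of $(\lambda,k)$: it multiplies the $\sigma$-isotypic part by $a(\Lambda_\sigma+\lambda')$. This action commutes with $\hat D$. For $a\in\Z:=\Pol(V)^{W_\g}$, it is the action of the center of $U(\g_1)$. We write $a^\natural$ for the average of $a$ over $W_\g$.

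\subsubsection*{The Paley-Wiener-Schwartz space of an operator}

Equip $\prod_{\lambda\in\aL^*_\C}\C[[\,\cdot-\lambda]]\otimes H^\tau[\mu]$ with the topology of agreement to finite order at finitely many points. For a $K$-stable subspace $\NN\subset\V_\tau$, let $\overline\NN$ be the product over $\mu$ of the closures of the spaces $\NN[\mu]$. We identify a holomorphic function with the family of Taylor series of its components.

The module $\V_\tau[\mu]$ is finitely generated over the center of $U(\g)$, and the above topology is the one defined by the cofinite ideals. By the Artin-Rees lemma, $\overline\NN[\mu]$ is therefore the completion of $\NN[\mu]$ for every submodule $\NN$. Since completion is exact,
\begin{equation}\label{eq:AR}
\overline{D\U_\gamma}=\hat D\,\overline{\U_\gamma},\qquad
\overline{\ker (D|_{\U_\gamma})}=\ker(\hat D|_{\overline{\U_\gamma}}).
\end{equation}
Entire $W_\g$-invariant functions preserve $\overline\NN$, because their finite jets are jets of elements of $\Z$.

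\begin{defn}[Paley-Wiener-Schwartz space of a submodule]
Let $\NN\subset\U_\tau$ be a $(\g,K)$-submodule. For $r,s\in\mathbb N$, let $PWS_{r,s}(\NN)$ be the Banach space of continuous functions $\psi:\aL^*_\C\times K\to E_\tau$, holomorphic in $\lambda$, such that $\psi\in\overline\NN$ and
\[
\|\psi\|_{r,s}:=\sup_{\lambda,k}\,(1+|\lambda|)^{-s}e^{-r|\re\lambda|}\,|\psi(\lambda,k)|<\infty .
\]
The union of these spaces is denoted by $PWS(\NN)$.
\end{defn}

By \eqref{eq:AR}, the condition $\psi\in\overline{D\U_\gamma}$ says that $\psi$ is formally divisible by $\hat D$.

Let $PWS_\tau$ be the Paley-Wiener-Schwartz space of \cite{OP1}. It is defined by growth conditions and by Delorme's intertwining conditions, each of which is a linear relation between finitely many Taylor coefficients. We use the following result, whose last part comes from Camporesi's Plancherel formula \cite{Cam}.

\begin{thm}[\cite{OP1}, Thm.~4 and the inversion formula in Sect.~6]\label{thm:OP}
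Let $\ell=0$. Then $\F:C_c^{-\infty}(X,\E_\tau)\to PWS_\tau$ is a topological isomorphism. An entire $\psi$ of $K$-type $\mu$ which satisfies the intertwining conditions and $\|\psi\|_{r,s}<\infty$ is the transform of a section supported in the closed ball $\overline B_r(o)$. For a test section $u$, the number $\langle f,u\rangle$ is a finite sum of integrals of
\[
\langle\F u(-\lambda,k),\,p(\lambda)\F f(\lambda,k)\rangle
\]
over $K$ and over fixed translates of subspaces of $i\aL^*$, with fixed polynomially bounded matrix densities $p$. \qed
\end{thm}

We call a smooth section \emph{finite} if it is finite under $K$ and under the center of $U(\g)$. Such sections are real analytic.

\begin{lem}\label{lem:basic}
\begin{itemize}
\item[(a)] $\F$ maps $C_c^{-\infty}(X,\E_\tau)$ bijectively onto $PWS(\U_\tau)$. Any family $\phi_\mu\in PWS_{r,s}(\U_\tau)[\mu]$ with $\|\phi_\mu\|_{r,s}\preceq1$ is the family of components of an element of $PWS(\U_\tau)$.
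\item[(b)] $\F f\in PWS(D\U_\gamma)$ if and only if $f$ annihilates all finite solutions of $D^tu=0$.
\item[(c)] For $\psi\in PWS(\U_\tau)$ there are $r,s,c,C$ such that
\[
|\psi_\mu(\lambda,k)|\le C(1+|\lambda|)^se^{r|\re\lambda|}\,e^{C|\lambda'|-c|\mu|}.
\]
\end{itemize}
\end{lem}

\begin{proof}
Clearly $\|\F f\|_{r,s}<\infty$ for some $r,s$. Consider a linear form which involves finitely many $K$-types and finitely many Taylor coefficients. Its composition with $\F$ is the pairing with a finite section $u$. Every finite section arises in this way: it is continuous on $\U_\tau$, hence agrees there with such a form, and an analytic section is determined by its Taylor series at $o$. For the same reason, the form vanishes on $D\U_\gamma$ if and only if $D^tu=0$. This proves (b). Taking $D=\mathrm{Id}$ shows that $\F f\in PWS(\U_\tau)$.

Let $\ell=0$, and let $\phi_\mu$ be as in (a). The intertwining conditions hold on $\U_\tau$, hence on its closure. Thus $\phi_\mu=\F f_\mu$, with $f_\mu$ supported in $\overline B_r(o)$. By the inversion formula, the norm of $f_\mu$ in a fixed Sobolev space is $\preceq1$. Hence $\sum_\mu f_\mu$ converges as a distribution. For $\ell>0$, apply this for each $\lambda''$. The inversion formula shows that the result is holomorphic in $\lambda''$ and of Paley-Wiener-Schwartz growth, so the Euclidean theorem applies. This proves (a).

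For $g$ in a compact set, $\log\mathbf a(g^{-1}k)$ and $\mathbf k(g^{-1}k)$ extend holomorphically in $k$ to a fixed neighbourhood of $K$ in $K_\C$. So $\psi(\lambda,\cdot)$ extends, with the bound $C(1+|\lambda|)^se^{r|\re\lambda|+C|\lambda'|}$. The Fourier components of a bounded holomorphic function on this neighbourhood decay like $e^{-c|\mu|}$, which gives (c).
\end{proof}

\section{Restriction to Levi subgroups and transfer}\label{sect:Levi}

Let $Q=LN_Q\supset P$ be a proper parabolic subgroup with split component $A_Q$, and put $K_L=K\cap L$. Let $L_1$ be the analytic subgroup belonging to the non-compact simple ideals of $\lL$. The group $L'=L_1\times A_Q$ is of the kind considered above and has smaller rank. We mark its objects by a superscript $L$. As $K_L=(K\cap L_1)M$, its Fourier transforms may be regarded as functions on $\aL^*_\C\times K_L$.

For a function $\psi$ on $\aL^*_\C\times K$, put $\psi^k(\lambda,k')=\psi(\lambda,kk')$ for $k'\in K_L$. The map $\psi\mapsto\psi^1$ kills $\nn_Q\V_\gamma$ and commutes with $\lL$ up to the character $\rho_Q$. Since $\U_\gamma=U(\nn_Q)U(\lL)E_\gamma$, it maps $\U_\gamma$ onto $\U^L_\gamma$. In particular, $\hat D$ is also the Fourier transform of an $L'$-invariant operator. We put
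\[
\I:=\{\psi\in\V_\gamma \mid \psi^k\in\U_\gamma^L\text{ for all }k\in K\}\supset\U_\gamma .
\]
Let $W_\lL\subset W_\g$ be the Weyl group of $\lL_\C$. The algebra $\Z_L:=\Pol(V)^{W_\lL}$ preserves $\I$. It contains the product $\Pi$ of the roots of $\hh$ in $\nn_{Q,\C}$, viewed as linear functions on $V$. All these roots are positive on $\varpi:=4\rho_Q$.

\subsubsection*{A $b$-function}

\begin{lem}\label{lem:b}
There are $b\in\Z_L$, whose leading form is a power of $\Pi/\Pi(\varpi)$, and a constant $C_Q$ with the following property. Put $d=\deg b$ and
\[
b_n(\zeta):=\prod_{l=1}^n l^{-d}\,b(\zeta+(l-1)\varpi).
\]
Then $b_n\I[\mu]\subset\Z_L\,\U_\gamma[\mu]$ whenever $n\ge C_Q(1+|\mu|)$.
\end{lem}

\begin{proof}
The Euclidean factor only tensors everything with $\Pol(\lambda'')$, so let $\ell=0$. Put $\I_0=\Z_L\U_\gamma$. We filter $\V_\gamma$ by the degree in $\lambda$ and identify $V$ with $\hh_\C$ by the Killing form.

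On $\gr\V_\gamma$, a homogeneous $a\in\Z_L$ acts by $a(\lambda)$, and $Y\in\g$ acts by $\langle Y,\Ad(k)\lambda\rangle$. Thus $\gr\U_\gamma$ consists of the functions $\gamma(k)^{-1}u(\Ad(k)\lambda)$ with $u\in\Pol(\pp)\otimes E_\gamma$.

The same description for $L'$ shows that a leading term of $\I$ has the form $u_k(\lambda)$. Here $k\mapsto u_k\in\Pol(\pp\cap\lL)\otimes E_\gamma\subset\Pol(\pp)\otimes E_\gamma$ is $K$-finite and $K_L$-equivariant. Expanding the right $K_L$-invariant function $k\mapsto k\cdot u_k$ in a basis gives
\begin{equation}\label{eq:grI}
\gr\I=\C[K/K_L]\cdot\gr\U_\gamma ,
\end{equation}
where $\C[K/K_L]$ is the algebra of $K$-finite functions.

\emph{Step 1: each $\I[\mu]/\I_0[\mu]$ is killed by an element of $\Z_L$ whose leading form is a power of $\Pi$.}
Let $p_1,\dots,p_q$ be basic invariants of $W_\g$. Their Jacobian with respect to basic invariants of $W_\lL$ is a non-zero multiple of $\Pi$. One of the latter can be taken to be $\langle\varpi,\cdot\rangle$. Cramer's rule therefore gives $\Pi\varpi=\sum_ia_i\nabla p_i$ with $a_i\in\Z_L$. Extending the $p_i$ to invariants on $\g$, we get
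\[
\Pi(\lambda)\,\langle Y,\Ad(k)\varpi\rangle=\sum_ia_i(\lambda)\,\langle Y,\nabla p_i(\Ad(k)\lambda)\rangle .
\]
Multiplication by this function preserves $\gr\I_0$. The functions $\langle Y,\Ad(k)\varpi\rangle$ generate $\C[K/K_L]$, since $K_L$ is the stabilizer of $\varpi$. By \eqref{eq:grI}, some power $\Pi^e$ kills the finitely generated module $\gr(\I[\mu]/\I_0[\mu])$.

Lift homogeneous generators of this module, of degrees $d_i$, to elements $y_i$. Then $\Pi^ey_i\equiv\sum_ja_{ij}y_j$ modulo $\I_0$, where $a_{ij}\in\Z_L$ and $\deg a_{ij}<e\deg\Pi+d_i-d_j$. The element $\det(\Pi^e\delta_{ij}-a_{ij})$ has the required properties.

\emph{Step 2: shifting.}
Let $v_Q$ be the tensor square of a generator of $\bigwedge^{\dim\nn_Q}\nn_Q$. Let $F$ be the dual of the tensor square of $\bigwedge^{\dim\nn_Q}\g_\C$. For $v\in F$, the function $f_v(g)=\langle v,gv_Q\rangle$ satisfies $f_v(gman)=a^{\varpi}f_v(g)$.

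The restrictions $f_v|_K$ form a space $\mathcal L$. It contains $1$, and it generates $\C[K/K_L]$ because $K_L$ is the stabilizer of $v_Q$ in $K$. The formula
\[
\Phi(v\otimes\psi)(\lambda,k)=f_v(k)\,\psi(\lambda+\varpi,k)
\]
defines a $(\g,K)$-map $F\otimes\V_\gamma\to\V_\gamma$ with $\Phi(v\otimes a\psi)=a(\cdot+\varpi)\Phi(v\otimes\psi)$. It maps $F\otimes\I$ into $\I$, since $\U^L_\gamma$ is stable under translation by $\varpi\in\aL_Q^*$.

Define $\Z_L$-stable submodules by $\I_{n+1}=\Phi(F\otimes\I_n)$. The module $\I_1$ is generated over $\Z_LU(\g)$ by the finite-dimensional space $\Phi(F\otimes E_\gamma)$. So Step~1 gives $b$ as in the statement with $b\,\I_1\subset\I_0$. Applying $\Phi$ repeatedly, we obtain $b(\cdot+l\varpi)\I_{l+1}\subset\I_l$. Hence $b_n\I_n\subset\I_0$.

\emph{Step 3: $\I[\mu]\subset\I_n$ for $n\ge C_Q(1+|\mu|)$.}
It suffices to prove this for the graded spaces. Let $\mathcal R_n$ be the span of the products of an element of $\Z_L$, an element of $\Pol(\pp)$ and $n$ elements of $\mathcal L$, viewed as functions of $(\lambda,k)$. Then $\mathcal R_nE_\gamma\subset\gr\I_n$. The algebra $\mathcal R=\bigcup\mathcal R_n$ is finitely generated, and $\gr\I=\mathcal RE_\gamma$ by \eqref{eq:grI}.

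By taking Cartan products, we find a finite-dimensional $K$-module $V_0$ such that the dual of each $\mu$ occurs in $\Pol^j(V_0)$ for some $j\le C|\mu|$. Grade $(\Pol(V_0)\otimes\mathcal R)^K$ and $(\Pol(V_0)\otimes\gr\I)^K$ by the degree on $V_0$. By Hilbert's theorem, the first is a finitely generated algebra and the second is a finitely generated module over it. The degree zero part $\mathcal R^K\subset\Pol(\aL^*_\C)$ is finite over $\Z_L$.

Choose $e$ such that $\mathcal R^K$ and the coefficients of the algebra generators lie in $\mathcal R_e$, and the coefficients of the module generators lie in $\mathcal R_eE_\gamma$. Then all elements of degree $j$ of the module have coefficients in $\mathcal R_{e(j+2)}E_\gamma$. If $\Pol^j(V_0)$ contains the dual of $\mu$, these coefficients span a space containing $\gr\I[\mu]$.
\end{proof}

\subsubsection*{The transfer from $L$ to $G$}

Let $W^\aL$ be the stabilizer of $\aL_1$ in $W_\g$. Recall that $W^\aL/W_\mm=W$, and that elements of $\aL^*_{1,\C}$ which are conjugate under $W_\g$ are conjugate under $W$ (\cite{Hel2}, Ch.~VII, \S8, applied to generic real combinations of the real and imaginary parts).

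Fix $\gamma$ and $\tau$. We call the affine subspaces $u(\Lambda_\sigma+\aL^*_{1,\C})$, where $u\in W_\g$ and $\sigma\subset(\gamma\oplus\tau)|_M$, the \emph{sheets}. Those with $u\notin W_\lL W^\aL$ are called \emph{spurious}. We have
\begin{equation}\label{eq:spur}
\zeta\in\aL^*_{1,\C},\quad\Pi(\zeta)\ne0,\quad u\notin W_\lL W^\aL
\quad\Longrightarrow\quad W_\lL\zeta\cap u\,\aL^*_{1,\C}=\emptyset .
\end{equation}
Indeed, otherwise $u'\zeta=uw\zeta$ with $u'\in W_\lL$ and $w\in W^\aL$. But the stabilizer of $\zeta$ is generated by reflections, so it lies in $W_\lL$.

For $\lambda\in i\aL^*$ and $w\in W$, the representations $\pi_{\sigma,\lambda}$ and $\pi_{w\sigma,w\lambda}$ are unitarily equivalent. For generic $\lambda$, the $\pi_{\sigma,\lambda}$ are irreducible and mutually inequivalent (Bruhat; see \cite{War}, Sect.~5.5). Hence, for generic $\lambda\in i\aL^*$, evaluation at $\lambda$ maps $\U_\gamma[\mu]$ onto $H^\gamma[\mu]$. Moreover, there is an operator $\Theta_w(\lambda)$ on $H^\gamma[\mu]$, unitary for the $L^2(K)$-norm, with
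\[
x(\lambda)=\Theta_w(\lambda)\,x(w\lambda),\qquad x\in\U_\gamma[\mu].
\]
This identity shows that $\Theta_w$ is rational in $\lambda$, and that $\hat D(\lambda)\Theta_w(\lambda)=\Theta_w(\lambda)\hat D(w\lambda)$, where on the left we use the operator for $\gamma$ and on the right the one for $\tau$. The identity extends to entire functions in $\overline{\U_\gamma}[\mu]$. Also, $\Theta_w$ maps the $w\sigma$-isotypic part to the $\sigma$-isotypic part.

For an entire function $y$ with values in $H^\gamma[\mu]$ or $H^\tau[\mu]$, define
\[
t_Q(y)(\lambda):=\frac{|W_\lL W^\aL|}{|W_\g|\,|W|}\sum_{w\in W}\Theta_w(\lambda)\,y(w\lambda).
\]
Let $a$ be entire, $W_\lL$-invariant and zero on the spurious sheets. Then
\begin{equation}\label{eq:trace}
t_Q(a\psi)=a^\natural\psi
\end{equation}
for all entire $\psi$ in $\overline{\U_\gamma}[\mu]$ or $\overline{\U_\tau}[\mu]$. Indeed, the term with index $w$ is $(a\circ\tilde w)\psi$, where $\tilde w\in W^\aL$ lifts $w$, and the elements outside $W_\lL W^\aL$ do not contribute to $a^\natural$ on $\Lambda_\sigma+\aL^*_{1,\C}$.

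\begin{lem}\label{lem:transfer}
Let $b^\circ\in\Z_L$ be non-zero and vanish on the spurious sheets, and let $n\ge C_Q(1+|\mu|)$. Let $B$ be an entire $W_\lL$-invariant function divisible by $b^\circ b_n$. Let $\phi\in\overline\I[\mu]$ be entire with $\|B\phi\|_{r,s}<\infty$. Then
\[
t_Q(B\phi)\in PWS_{r,s}(\U_\gamma),\qquad\|t_Q(B\phi)\|_{r,s}\preceq\|B\phi\|_{r,s}.
\]
If $\hat D\phi\in\overline{\U_\tau}$, then $\hat D\,t_Q(B\phi)=B^\natural\hat D\phi$.
\end{lem}

\begin{proof}
By Lem.~\ref{lem:b} and \eqref{eq:trace}, $t_Q$ maps $b^\circ b_n\I[\mu]$ into $\U_\gamma[\mu]$. The function $y=B\phi$ is a limit, in the sense of jets, of elements $y_i$ of this space. Let $p_0$ be a common denominator of the $\Theta_w$. Then $p_0t_Q(y)$ is entire and is the limit of $p_0t_Q(y_i)$. At each point, multiplication by $p_0$ raises the order of vanishing by a fixed amount. So $t_Q(y_i)$ converges, and $p_0t_Q(y)$ is formally divisible by $p_0$. Thus $t_Q(y)$ is entire and lies in $\overline{\U_\gamma}$.

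Division by a polynomial preserves Paley-Wiener-Schwartz growth. Hence $\|t_Q(y)\|_{r,s'}<\infty$ for some $s'$, which may depend on $\mu$. On $i\aL^*$, unitarity gives
\[
\|t_Q(y)(\lambda)\|_{L^2(K)}\le\|y\|_{r,s}(1+|\lambda|)^s.
\]
For $\xi\in i\aL^*$ and a unit vector $\omega\in\aL^*$, apply the Phragm\'en-Lindel\"of theorem on $\re z>0$ to
\[
t_Q(y)(\xi+z\omega)\,e^{-rz}(1+|\xi|+z)^{-s}.
\]
This extends the bound to all $\lambda$, with a factor $C_se^{r|\re\lambda|}$. On $H^\gamma[\mu]$, the supremum norm is $\preceq$ the $L^2$-norm, and the estimate follows. The last assertion follows from $\hat Dt_Q=t_Q\hat D$ and \eqref{eq:trace}.
\end{proof}

\section{Partitions of unity by multipliers}\label{sect:mult}

Let $G$ have positive rank. We measure growth on $V$ by
\[
\Omega_n(\zeta):=\prod_{l=1}^n\Big(1+\frac{1+|\zeta|}{l}\Big)\ge2+|\zeta| .
\]
The function $\log\Omega_n$ is plurisubharmonic. Comparison with an integral gives $\log\Omega_n(\zeta)\le n\,h((1+|\zeta|)/n)$, where $h(x)=(1+x)\log(1+x)-x\log x$. The function $h$ is increasing, tends to $0$ as $x\to0$, and satisfies $h(x)\le1+\log(1+x)$. For $n\ge1/\epsilon$ we obtain
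\begin{equation}\label{eq:Omega}
\Omega_n(\zeta)\le e^{h(3\epsilon)n}\ \text{ if }|\zeta|\le2\epsilon n,\qquad
\Omega_n(\zeta)\le(C_\epsilon\varrho/n)^n\ \text{ if }\varrho\ge\max(|\zeta|/2,\epsilon n).
\end{equation}

\begin{lem}\label{lem:cover}
There are finitely many open cones $\Gamma_j$ covering $V\setminus\{0\}$, polynomials $g_{j,n}$, an integer $C_0$ and a cofinite ideal $J\subset\Z$, all depending only on $\gamma$ and $\tau$, such that:
\begin{itemize}
\item[(i)] For each $j$, either the $g_{j,n}$ vanish on all sheets, or they are a fixed $W_\g$-translate of $b^\circ b_n$ as in Lem.~\ref{lem:transfer}, for some $Q=Q_j$.
\item[(ii)] $|g_{j,n}|\le\Omega_n^{C_0}$ on $V$, and $|g_{j,n}|\ge\Omega_n^{-C_0}$ on $\Gamma_j\cap\{|\zeta|\ge C_0\}$.
\item[(iii)] For $z\in J$ there is an integer $C_1$ such that, for all large $n$, we have $z^{q+2}=\sum_jS_j$, where $S_j$ is entire, divisible by $g_{j,n}$, and $|S_j|\le\Omega_n^{C_1}$.
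\end{itemize}
\end{lem}

\begin{proof}
Let $0\neq\zeta_0\in V$. Suppose first that $\zeta_0\notin W_\g\aL^*_{1,\C}$. Take for $g_n$ a product of affine functions, one vanishing on each sheet, whose linear parts are non-zero at $\zeta_0$. Then (ii) holds on a conic neighbourhood of $\zeta_0$.

Otherwise, conjugate $\zeta_0$ into $\aL^*_{1,\C}$ so that $\im\zeta_0$ is dominant, or $\re\zeta_0$ if $\im\zeta_0=0$. This vector is positive on some simple restricted root. Let $Q$ be the maximal parabolic subgroup whose Levi factor omits this root. Then $\Pi(\zeta_0+t\varpi)\ne0$ for all $t\ge0$. By \eqref{eq:spur}, there is a $W_\lL$-invariant product $b^\circ$ of affine functions which vanishes on the spurious sheets and whose leading form is non-zero at $\zeta_0$. Put $g_n=b^\circ b_n$.

For large $\zeta$ in a conic neighbourhood of $\zeta_0$, we have $|b^\circ(\zeta)|\ge c$ and $|b(\zeta+t\varpi)|\ge c(1+t)^d$ for all $t\geq0$. Put $x=(1+|\zeta|)/l$. Everywhere on $V$, the $l$-th factor of $b_n$ differs from $1$ by at most $Cx(1+x)^{d-1}$. So its modulus is at most $(1+x)^C$ on $V$, and at least $(1+x)^{-C}$ in the region just described. Compactness of the unit sphere now gives (i) and (ii).

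On the ball $|\zeta|\le C_0$, the same lower bound holds for all factors with $l$ larger than some $l_0$. Let $J$ be the intersection of $\Z$ with the ideal generated by the $g_{j,l_0}$. It is cofinite, since by (ii) the common zeros form a bounded set. For $z\in J$ and $n\ge l_0$, it follows that $|z|\le\Omega_n^C|g|$ on all of $V$, where $g=(g_{j,n})_j$.

We use Skoda's theorem (\cite{Sko}, Thm.~1) in the following form. If $\omega$ is plurisubharmonic on $\C^q$, $f$ is entire and $I=\int|f|^2|g|^{-2q-4}e^{-\omega}<\infty$, then $f=\sum u_jg_{j,n}$ with entire $u_j$ and $\int|u|^2|g|^{-2q-2}e^{-\omega}\le(q+1)I$.

Take $f=z^{q+2}$ and $\omega=C\log\Omega_n$, with $C$ so large that $I$ is bounded in $n$. Note that $\Omega_n(\zeta')\le\Omega_n(\zeta)^2$ for $|\zeta'-\zeta|\le1$. The mean value inequality therefore gives $|u_j|\le\Omega_n^{C}$, which proves (iii).
\end{proof}

Let $\varphi$ be the Laplace transform of a smooth radial probability density supported in the unit ball of $V_\R^*$. Then
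\begin{equation}\label{eq:phi}
|\varphi(R\zeta/p)^p|\le e^{R|\re\zeta|}\min\Big(1,\frac{C_2\,p}{R|\zeta|}\Big)^p .
\end{equation}
Let $p$ be a fixed multiple of $n$ with $p\ge C_1n$, and let $R$ be large in terms of $\epsilon$. Then \eqref{eq:Omega} yields
\begin{equation}\label{eq:bump}
|\varphi(R\zeta/p)^p|\le e^{R|\re\zeta|}\,e^{-n}\,\Omega_n(2\zeta)^{-C_1}\qquad\text{for }|\zeta|\ge\epsilon n .
\end{equation}

\begin{lem}\label{lem:partition}
Given $C_1\in\mathbb N$ and $\epsilon>0$, there are $R$ and $C$ such that, for all large $n$, we have $1=m+\sum_jB_j$ with entire functions $m$ and $B_j$, where $B_j$ is divisible by $g_{j,n}$ and
\[
|m|+|B_j|\le Cn^qe^{R|\re\zeta|}\ \text{ on }V,\qquad
|m|\le Cn^qe^{R|\re\zeta|}\,e^{-n}\Omega_n^{-C_1}\ \text{ for }|\zeta|\ge2\epsilon n .
\]
\end{lem}

\begin{proof}
Put $\nu=2C_0+C_1+q+1$ and $p=2(2\nu+C_0)n$. Let $\kappa(\zeta)=Z^{-1}\varphi(R\zeta/p)^p$, where $Z$ is chosen so that $\kappa$ has integral $1$ over $iV_\R$. There $\varphi$ is real and at least $1-|\xi|^2/2$, so $Z\ge cR^{-q}$. By analytic continuation and \eqref{eq:phi},
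\begin{equation}\label{eq:kappa}
\int_{iV_\R}\kappa(\zeta-\xi)\,d\xi=1,\qquad
\int_{iV_\R}|\kappa(\zeta-\xi)|\,d\xi\le C_Rn^qe^{R|\re\zeta|}.
\end{equation}

Choose $0<\delta\le1/2$ and a measurable partition of $\{\xi\in iV_\R\mid|\xi|\ge\epsilon n\}$ into sets $\Xi_j$, such that the closed ball of radius $\delta|\xi|$ about $\xi\in\Xi_j$ lies in $\Gamma_j$. The number $\delta$ depends only on the cones. For $\xi\in\Xi_j$, let $T_\xi$ be the Taylor polynomial of $1/g_{j,n}$ at $\xi$ of degree $\nu n-1$, and put $r_\xi=1-g_{j,n}T_\xi$. Define
\[
B_j(\zeta)=g_{j,n}(\zeta)\int_{\Xi_j}T_\xi(\zeta)\kappa(\zeta-\xi)\,d\xi,\qquad m=1-\sum_jB_j .
\]
On the ball about $\xi$, Lem.~\ref{lem:cover}(ii) and Cauchy's estimates give $|T_\xi|\le\nu n\,\Omega_n(2\xi)^{C_0}$. In particular, the integral converges locally uniformly. By \eqref{eq:kappa},
\[
m(\zeta)=\int_{|\xi|<\epsilon n}\kappa(\zeta-\xi)\,d\xi+\int_{|\xi|\ge\epsilon n}r_\xi(\zeta)\kappa(\zeta-\xi)\,d\xi .
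\]
The first integral obeys both bounds claimed for $m$, by \eqref{eq:kappa} and \eqref{eq:bump}. Here we use that $|\zeta-\xi|\ge|\zeta|/2$ when $|\zeta|\ge2\epsilon n$.

The polynomial $r_\xi$ vanishes to order $\nu n$ at $\xi$ and has degree at most $(\nu+C_0)n$. Put $y=|\zeta-\xi|/(\delta|\xi|)$. Estimating the homogeneous parts of $r_\xi$ on the ball gives
\[
|r_\xi(\zeta)|\le Cn^2\,\Omega_n(2\xi)^{2C_0}\max(y^{\nu n},y^{(\nu+C_0)n}).
\]
Let $y_0=C_2p/(R\delta|\xi|)$, which is at most $1$ if $R$ is large in terms of $\epsilon$. Since $p\ge(2\nu+C_0)n$,
\[
\max(y^{\nu n},y^{(\nu+C_0)n})\min(1,y_0/y)^p\le\Big(\frac{y_0}{\max(1,y)}\Big)^{\nu n}\le\Big(\frac{C_3n}{R\varrho}\Big)^{\nu n},
\]
where $\varrho=|\xi|+|\zeta|$ and $C_3=3C_2p/(\delta n)$.

By \eqref{eq:Omega}, $\Omega_n(2\xi)^{2C_0}\Omega_n(\zeta)^{C_1}\le(C_\epsilon\varrho/n)^{(2C_0+C_1)n}$. For $R$ large, the choice of $\nu$ therefore gives
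\[
|r_\xi(\zeta)\kappa(\zeta-\xi)|\le C_R\,e^{R|\re\zeta|}\,e^{-n}\,\Omega_n(\zeta)^{-C_1}(n/|\xi|)^{q+1}.
\]
Integration over $|\xi|\ge\epsilon n$ completes the estimates for $m$. The bound for $B_j=\int_{\Xi_j}(1-r_\xi)\kappa(\zeta-\xi)\,d\xi$ follows from the last inequality and \eqref{eq:kappa}.
\end{proof}

\section{The Paley-Wiener-Schwartz theorem with division and its proof}\label{sect:main}

We can now formulate the main result.

\begin{thm}[Topological Paley-Wiener-Schwartz theorem with division]\label{thm:main}
Let $D$ be an invariant differential operator from $\E_\gamma$ to $\E_\tau$.
\begin{itemize}
\item[(a)] We have $PWS(D\U_\gamma)=\hat D\cdot PWS(\U_\gamma)$. Equivalently, the Fourier transform is a bijection from $D\,C_c^{-\infty}(X,\E_\gamma)$ onto $PWS(D\U_\gamma)$.
\item[(b)] Let $\ell=0$. Then $PWS(D\U_\gamma)$ is closed in $PWS_\tau$, and $v\mapsto\F(Dv)$ induces a topological isomorphism from $C_c^{-\infty}(X,\E_\gamma)/\ker D$ onto it.
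\end{itemize}
\end{thm}

\begin{req}
For $D=\mathrm{Id}$ this is the isomorphism of Thm.~\ref{thm:OP}, which our proof uses. Since $U(\g)$ is Noetherian, every submodule of $\U_\tau$ is of the form $D\U_\gamma$.
\end{req}

We prove (a) by induction on the rank. In rank $0$ it is the Euclidean division theorem: formal divisibility implies divisibility by an entire function, by flatness and Cartan's Theorem~B, and (\cite{Hor}, Thm.~7.6.11) supplies a quotient with the required growth. From now on, let $G$ have positive rank, and assume (a) for all groups of smaller rank.

\subsubsection*{Division up to a cofinite ideal}

\begin{lem}\label{lem:lift}
Fix a proper parabolic subgroup $Q\supset P$ and $r,s$. There are $r',s'$ such that every $\psi\in PWS_{r,s}(D\U_\gamma)[\mu]$ equals $\hat D\phi$ for some entire $\phi\in\overline\I[\mu]$ with $\|\phi\|_{r',s'}\preceq\|\psi\|_{r,s}$.
\end{lem}

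\begin{proof}
By the induction hypothesis, the Banach space $PWS^L_{r,s}(\hat D\U^L_\gamma)$ is contained in the union of the spaces $\hat D\,PWS^L_{r',s'}(\U^L_\gamma)$. By Baire's theorem and the open mapping theorem, there are $r',s',C$ such that each of its elements $\chi$ has a preimage with $\|\cdot\|_{r',s'}\le C\|\chi\|_{r,s}$.

The functions $\psi^k$ lie in this Banach space and span a $K_L$-stable subspace $Y$ of dimension $\preceq1$. Lift an Auerbach basis of $Y$ and average the resulting linear map over $K_L$. This gives an equivariant right inverse $S:Y\to PWS^L_{r',s'}(\U^L_\gamma)$ of $\hat D$, of norm $\preceq1$.

Put $\phi(\lambda,k)=(S\psi^k)(\lambda,1)$. Then $\phi^k=S\psi^k$, the function $\phi$ has type $\mu$, and $\hat D\phi=\psi$. Given finitely many points and an order, there is an equivariant map $Y\to\U^L_\gamma$ which agrees with $S$ to this order at these points. Using it in place of $S$ gives an element of $\I[\mu]$. Thus $\phi\in\overline\I$.
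\end{proof}

\begin{prop}\label{prop:key}
Let $J$ be the ideal of Lem.~\ref{lem:cover}, which depends only on $\gamma$ and $\tau$. Then
\[
z^{q+2}\,PWS(D\U_\gamma)\subset\hat D\cdot PWS(\U_\gamma)\qquad\text{for all }z\in J.
\]
\end{prop}

\begin{proof}
Let $\psi\in PWS_{r,s}(D\U_\gamma)$, with $r,s$ large enough for Lem.~\ref{lem:basic}(c). Take $C_1$ from Lem.~\ref{lem:cover}(iii). For $\mu\in\widehat K$, put $n=n_0+\lceil\max_jC_{Q_j}(1+|\mu|)\rceil$.

By Lem.~\ref{lem:basic}(c), there is $0<c_1\le1$, independent of $n_0$, such that
\begin{equation}\label{eq:decay}
|\psi_\mu(\lambda,k)|\le Ce^{-c_1n}(1+|\lambda|)^se^{r|\re\lambda|}
\quad\text{if }|\Lambda_\sigma+\lambda'|\le2c_1n\text{ for some }\sigma\subset\tau|_M.
\end{equation}
Choose $\epsilon\le c_1$ with $C_1h(3\epsilon)\le c_1$. Then choose $R$ by Lem.~\ref{lem:partition}, and finally $n_0$ so large that Lem.~\ref{lem:cover}(iii) and Lem.~\ref{lem:partition} apply.

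Average the identities $1=m+\sum B_j$ and $z^{q+2}=\sum S_j$ over $W_\g$, and write $m$ for $m^\natural$. The indices of the first kind in Lem.~\ref{lem:cover}(i) contribute zero on the sheets, and we drop them. For the others, we translate $B_j$ and $S_j$ by an element of $W_\g$ and average over $W_\lL$. They become $W_\lL$-invariant and divisible by $b^\circ b_n$, while $B_j^\natural$, $S_j^\natural$ and all bounds are unchanged. From $1=(1+m)(1-m)+m^2$ we get, on the sheets,
\begin{equation}\label{eq:split}
z^{q+2}=\sum_j\big(z^{q+2}(1+m)B_j\big)^\natural+\sum_j(mS_j)^\natural\,m .
\end{equation}
Distinguish the cases $|\zeta|\le2\epsilon n$ and $|\zeta|\ge2\epsilon n$. Then Lem.~\ref{lem:partition}, \eqref{eq:Omega} and \eqref{eq:decay} give
\[
\|m\psi_\mu\|_{r+R,s}\preceq e^{-c_1n},\qquad|mS_j|\preceq e^{c_1n}e^{R|\re\zeta|}.
\]

Both $\psi_\mu$ and $m\psi_\mu$ lie in $PWS_{r+R,s}(D\U_\gamma)$. Apply Lem.~\ref{lem:lift} for $Q_j$. We obtain $\phi_j$ and $\phi_j'$ with
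\[
\hat D\phi_j=\psi_\mu,\quad\hat D\phi_j'=m\psi_\mu,\qquad
\|\phi_j\|_{r',s'}\preceq1,\quad\|\phi'_j\|_{r',s'}\preceq e^{-c_1n},
\]
where $r',s'$ do not depend on $\mu$. Put
\[
\phi_\mu:=\sum_jt_{Q_j}\big(z^{q+2}(1+m)B_j\,\phi_j\big)+\sum_jt_{Q_j}\big(mS_j\,\phi_j'\big).
\]
By Lem.~\ref{lem:transfer}, $\phi_\mu$ lies in $PWS_{r'',s''}(\U_\gamma)$ for fixed $r'',s''$, and its norm is $\preceq1$. By the same lemma and \eqref{eq:split}, $\hat D\phi_\mu=z^{q+2}\psi_\mu$. Lem.~\ref{lem:basic}(a) assembles the $\phi_\mu$ into an element of $PWS(\U_\gamma)$.
\end{proof}

\subsubsection*{The obstruction groups}

A finitely generated $(\g,K)$-module $\M$ has a resolution
\[
\cdots\xrightarrow{D_2}\U_{\tau_1}\xrightarrow{D_1}\U_{\tau_0}\to\M\to0 .
\]
For $i\geq0$, put
\[
T_i(\M):=PWS(D_{i+1}\U_{\tau_{i+1}})\big/\hat D_{i+1}PWS(\U_{\tau_{i+1}}).
\]
Call $\M$ \emph{acyclic} if all these groups vanish. Part (a) of the theorem says that $T_0(\operatorname{coker}D)=0$.

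By \eqref{eq:AR}, $T_i(\M)$ is the homology in degree $i+1$ of the complex $\overline{\U_{\tau_\bullet}}/PWS(\U_{\tau_\bullet})$. So the $T_i$ are derived functors, and they form long exact sequences. They vanish for $i\ge\dim X$, since the relative Koszul resolution bounds the projective dimension by $\dim X$.

Again by \eqref{eq:AR}, $T_i(\M)$ is for $i\ge1$ the $i$-th homology of $C_c^{-\infty}(X,\E_{\tau_\bullet})$. The zeroth homology $\M_c$ of this complex is right exact in $\M$ and contains $T_0(\M)$.

\begin{lem}\label{lem:dual}
$\M$ is acyclic if and only if the transposed complex $C^\infty(X,\E_{\tilde\tau_\bullet})$ is exact in positive degrees and the finite solutions are dense in $\ker D_1^t$.
\end{lem}

\begin{proof}
Let $\M$ be acyclic. By Lem.~\ref{lem:basic}(b), each $D_i$ has weakly closed range. The closed range theorem for Fr\'echet spaces gives
\[
\operatorname{im}D_i^t=(\ker D_i)^\perp=(\operatorname{im}D_{i+1})^\perp=\ker D^t_{i+1}.
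\]
Moreover, $\ker D_1^t$ and its finite elements have the same annihilator $\operatorname{im}D_1$, which gives the density.

Conversely, exactness implies that all ranges are closed, so $\operatorname{im}D_{i+1}=(\ker D_{i+1}^t)^\perp$. For $i\ge1$ this equals $\ker D_i$. For $i=0$ it is, by density, the annihilator of the finite solutions.
\end{proof}

For a finite-dimensional $P$-module $E$, let $I(E)$ and $I^\omega(E)$ be the spaces of $K$-finite and of real analytic sections of $G\times_PE$. Both are exact in $E$. The irreducible $P$-modules are the $E_{\sigma,\lambda}$, on which $man$ acts by $a^{\lambda+\rho}\sigma(m)$.

\begin{lem}\label{lem:HC}
Let $\ell=0$. Then every $I(E)$ is acyclic.
\end{lem}

\begin{proof}
A map $\U_\tau\to I(E)$ extends by integration to a map $C_c^{-\infty}(X,\E_\tau)\to I^\omega(E)$. This gives a natural map $\theta_E:I(E)_c\to I^\omega(E)$. The finite solutions correspond to the $K$-finite linear forms on $I(E)$, so $\ker\theta_E=T_0(I(E))$.

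Call $E$ \emph{good} if $\theta_E$ is bijective and $T_i(I(E))=0$ for $i\ge1$. If $E$ is good, so is $E\otimes F$ for each finite-dimensional $G$-module $F$, because $\U_\tau\otimes F\cong\U_{\tau\otimes F}$ and likewise for distributions.

Use Section~\ref{sect:Levi} with $Q=P$ and $\gamma=\tau\supset\sigma$, so that $\I=\V_\tau$. Fix $\lambda_0$ and put $\lambda_j=\lambda_0+j\varpi$. We claim that $E_{\sigma,\lambda_j}$ is good for large $j$.

\emph{Acyclicity.} For large $j$, no $b_n$ vanishes at a point $\Lambda_{\sigma'}+\lambda_j$ with $\sigma'\subset\tau|_M$. The module $\I_0=\Z_L\U_\tau$ is finitely generated and stable under $\Pol(\aL^*_\C)$. By Lem.~\ref{lem:b}, it agrees with $\V_\tau$ after localization at $\lambda_j$. So the Koszul complex of $\I_0$ at $\lambda_j$ resolves the principal series $H$ induced from $\tau|_M$ and $\lambda_j$.

Taking iterated mapping cones of a fixed resolution of $\I_0$, we get a resolution of $H$ whose terms do not depend on $j$. By Prop.~\ref{prop:key}, the elements of a cofinite ideal independent of $j$ act nilpotently on all $T_i(H)$. For large $j$, one of these elements acts invertibly on $H$. Hence $H$ and its summand $I(E_{\sigma,\lambda_j})$ are acyclic.

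\emph{Surjectivity.} Put $\zeta_0=\Lambda_\sigma+\lambda_j$. For large $j$, it lies on no spurious sheet, by \eqref{eq:spur} applied to $\varpi$. Choose $b^\circ\in\Z_L$ which vanishes on the spurious sheets and on $W_\g\zeta_0\setminus W_\mm\zeta_0$, but not at $\zeta_0$. As in Lem.~\ref{lem:cover}, $|b^\circ b_n|\le\Omega_n^{C_1}$ for some $C_1$.

Let $\eta\in I^\omega(E_{\sigma,\lambda_j})$. Then $|\eta_\mu|\le Ce^{-c|\mu|}$, and we regard $\eta_\mu$ as a constant polynomial in $\V_\tau[\mu]$. Put $n=n_0+\lceil C_P(1+|\mu|)\rceil$, $p=C_1n$ and
\[
B=\varphi(R\zeta/p)^p\,b^\circ b_n .
\]
Choose $\epsilon$ small, then $R$ large, then $n_0$ large. By \eqref{eq:Omega}, \eqref{eq:phi} and \eqref{eq:bump}, we have $\|B\eta_\mu\|_{R,0}\preceq1$. Also $|B(\zeta_0)|^{-1}\preceq1$, since $\varphi(R\zeta_0/p)^p\to1$ and the $l$-th factor of $b_n(\zeta_0)$ is non-zero and equal to $1+O(1/l)$.

Write $b_n\eta_\mu=\sum a_ix_i$ with $a_i\in\Z_L$ and $x_i\in\U_\tau[\mu]$, and use \eqref{eq:trace}. By the choice of $b^\circ$, the $\sigma$-isotypic part of $t_P(B\eta_\mu)$ at $\lambda_j$ is $c_2B(\zeta_0)\eta_\mu$, with a fixed $c_2>0$. By Lem.~\ref{lem:transfer} and Lem.~\ref{lem:basic}(a), the functions $t_P(B\eta_\mu)/(c_2B(\zeta_0))$ are the components of some $\F f$. The class of $f$ is a preimage of $\eta$. This proves the claim.

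\emph{General $E$.} With $F$ from Lem.~\ref{lem:b}, pairing with $v_P$ gives a surjection $E_{\sigma,\lambda+\varpi}\otimes F\to E_{\sigma,\lambda}$. So every irreducible $E$ fits into an exact sequence
\[
0\to E_1\to E_0\to E\to0\qquad\text{with }E_0\text{ good}.
\]
Hence $\theta_E$ is surjective for irreducible $E$, and then for all $E$ by induction on the length. Since $\theta_{E_1}$ is surjective and $\theta_{E_0}$ is injective, $\theta_E$ is injective for irreducible $E$, and again for all $E$.

Thus $T_0(I(E))=0$ for all $E$, and $E\mapsto I(E)_c$ is exact. For irreducible $E$, the long exact sequence gives $T_1(I(E))=0$ and $T_{i+1}(I(E))\cong T_i(I(E_1))$ for $i\ge1$. Induction on $i$ and on the length finishes the proof.
\end{proof}

\begin{proof}[End of the proof of Thm.~\ref{thm:main}]
We show by descending induction on $i\ge0$ that $T_i$ vanishes on all finitely generated modules. Assume that $T_{i+1}=0$, so that $T_i$ is left exact. By Noetherian induction, it suffices to find in each $\M\ne0$ a non-zero submodule on which $T_i$ vanishes.

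Choose a non-zero submodule $\M'$ whose annihilator $\mathfrak q\subset\Z$ is maximal among the annihilators of non-zero submodules. Then every $z\notin\mathfrak q$ is injective on $\M'$.

Suppose that $\mathfrak q$ is not cofinite. Then the ideal $J$ which Prop.~\ref{prop:key} attaches to $T_i(\M')$ contains some $z\notin\mathfrak q$. This element acts on $T_i(\M')$ both injectively and nilpotently. So $T_i(\M')=0$.

Suppose that $\mathfrak q$ is cofinite. Then each vector of $\M'$ generates a Harish-Chandra module for $G_1$, so $\M'$ contains an irreducible one, say $\pi$. Let $\mathcal A$ be a non-zero cyclic $\Pol(\lambda'')$-submodule of $\Hom_{\g_1,K}(\pi,\M')$. By Schur's lemma, $\pi\otimes\mathcal A$ embeds into $\M'$. By Casselman's subrepresentation theorem (\cite{Wal}, Thm.~3.8.3), it also embeds into some $I(E)\otimes\mathcal A$. By left exactness, it remains to see that the latter module is acyclic.

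Now $I(E)$ is acyclic for $G_1$ by Lem.~\ref{lem:HC}, and $\mathcal A$ is acyclic for $\R^\ell$ by the rank $0$ case. The tensor product of their resolutions resolves $I(E)\otimes\mathcal A$. Its complex of smooth sections is the completed tensor product of the two complexes of Lem.~\ref{lem:dual}. The completed tensor product is exact on nuclear Fr\'echet spaces \cite{Gro}. Hence this complex is exact in positive degrees, and its solution space is the completed tensor product of the two solution spaces. Products of finite solutions span a dense subspace of it. By Lem.~\ref{lem:dual}, $I(E)\otimes\mathcal A$ is acyclic.

So every finitely generated module is acyclic, which proves (a).

By (a) and Lem.~\ref{lem:basic}(b), the range of $D$ is closed. The spaces $C_c^{-\infty}(X,\E_*)$ are strong duals of Fr\'echet-Schwartz spaces. This class is stable under passing to closed subspaces, and the open mapping theorem holds in it. Together with Thm.~\ref{thm:OP}, this proves (b).
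\end{proof}

\section{Solvability of invariant systems}\label{sect:solv}

Let $D$ be an invariant differential operator from $\E_\gamma$ to $\E_\tau$. Since $U(\g)$ is Noetherian, there is an invariant operator $\widetilde D$ from $\E_\tau$ to some $\E_\delta$ such that
\[
\U_{\tilde\delta}\xrightarrow{\ \widetilde D^t\ }\U_{\tilde\tau}\xrightarrow{\ D^t\ }\U_{\tilde\gamma}
\]
is exact. This is the integrability condition of \cite{OP2}, and part (a) below is Conjecture~1 of that paper.

\begin{thm}[Ehrenpreis-Malgrange theorem for symmetric spaces]\label{thm:solv}
\leavevmode
\begin{itemize}
\item[(a)] For $g\in C^\infty(X,\E_\tau)$, the equation $Du=g$ has a solution $u\in C^\infty(X,\E_\gamma)$ if and only if $\widetilde Dg=0$.
\item[(b)] Every smooth solution of $Du=0$ is a limit in $C^\infty(X,\E_\gamma)$ of finite solutions.
\item[(c)] For every finitely generated $(\g,K)$-module $\M$, admissible or not, we have $\operatorname{Ext}^i_{(\g,K)}(\M,C^\infty(G)_K)=0$ for all $i>0$. Here $C^\infty(G)_K$ is the module of right $K$-finite smooth functions.
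\end{itemize}
\end{thm}

\begin{proof}
We have shown that every finitely generated module is acyclic. Continue the above sequence to a resolution of $\operatorname{coker}D^t$. Then Lem.~\ref{lem:dual} gives (a) and (b). It also gives (c), since $\Hom_{(\g,K)}(\U_\tau,C^\infty(G)_K)=C^\infty(X,\E_{\tilde\tau})$.
\end{proof}

The division theorem also holds for test sections.

\begin{cor}
A section $f\in C_c^\infty(X,\E_\tau)$ lies in $D\,C_c^\infty(X,\E_\gamma)$ if and only if $\F f\in\overline{D\U_\gamma}$.
\end{cor}

\begin{proof}
Necessity is clear. Let $f$ satisfy the condition and be supported in $\overline B_r(o)$. By Thm.~\ref{thm:main}(a) and Lem.~\ref{lem:basic}(b), $f$ lies in the closed $G$-invariant space $D\,C_c^{-\infty}(X,\E_\gamma)$. The $L^2$-sections in this space with support in $\overline B_{r+1}(o)$ form a Hilbert space. On it, Baire's theorem gives a bounded linear right inverse $S$ of $D$, with values in a Sobolev space of sections supported in a fixed ball.

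Let $\chi\in C_c^\infty(G)$ have integral $1$ and support near $e$, and put
\[
v=\int_G\chi(g)\,gS(g^{-1}f)\,dg .
\]
Then $Dv=f$. For $x\in G$ near $e$, we have $xv=\int_G\chi(x^{-1}g)\,gS(g^{-1}xf)\,dg$, which depends smoothly on $x$ in the Sobolev norm. So all derivatives of $v$ lie in one Sobolev space, and $v$ is smooth.
\end{proof}

\begin{req}
Our proof enlarges supports. If $f$ is supported in $\overline B_r(o)$ and lies in the range of $D$, we do not show that it has a preimage supported in the same ball. For this reason, Thm.~\ref{thm:solv} is a statement about all of $X$, and we make no claim about solvability on balls.
\end{req}

\end{document}
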